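\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\P{\mathcal P}
\def\W{\mathcal W}
\def\oM{\overline{\mathcal M}}
\def\Met{\mathrm{Met}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\ep{\varepsilon}

\title{Period maps and relative fundamental classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The numbers determined by a relative fundamental class are constant on the path components of its parameter space. In four-dimensional gauge theory, that space consists of the metrics whose periods avoid a system of walls. We determine its weak homotopy type by proving that, for every closed oriented manifold of dimension $2n\ge4$, the period map is a weak homotopy equivalence over each open subset of the period domain. In particular the period map is onto, which proves the surjectivity conjecture for all four-manifolds. It follows, without gluing theory, that when $b^+=1$ the $SU(N)$ instanton invariants depend only on the chamber of the period point. We also show that, in dimensions at least three, Poincar\'e duality is the only constraint on the $L^2$ inner products on cohomology.
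\end{abstract}

\maketitle

A moduli problem in geometric analysis comes with a space $\P$ of parameters and a family $\oM\to\P$ of compactified solution spaces. Ionel and Parker \cite{IP1,IP2} showed that if the compactification is thin, then the family has a relative fundamental class (RFC), and that the resulting numbers are constant on the path components of $\P$. What these numbers depend on is therefore a question about the topology of $\P$.

In Gromov--Witten theory $\P$ is contractible. For instantons on a $4$-manifold $X$ it need not be, because one must discard the metrics that admit reducible solutions. The remaining metrics form the space $\Met^\circ$ in a pullback diagram
\begin{equation}\label{0.1}
\begin{tikzcd}
\Met^\circ \arrow[hook]{r}\arrow{d} & \Met \arrow{d}{\Pi}\\
\D^\circ \arrow[hook]{r} & \D .
\end{tikzcd}
\end{equation}
Here $\D$ is the Grassmannian of maximal positive subspaces of $H^2(X;\R)$, the \emph{period map} $\Pi$ sends a metric to its space of self-dual harmonic forms, and $\D^\circ$ is the complement of an explicit system of walls. The bottom row of \eqref{0.1} is linear algebra. Three questions arise in passing to the top row:
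\begin{enumerate}\setlength{\itemsep}{4pt}
\item Is $\Pi$ onto?
\item If $b^+=1$, can two metrics with periods in the same chamber be joined in $\Met^\circ$?
\item What is the homotopy type of $\Met^\circ$?
\end{enumerate}

A positive answer to (1) is the surjectivity conjecture recorded by Katz \cite{Ka}. Gay and Kirby \cite{GK} showed how to make a single integral class of positive square self-dual. The strongest result we know is due to Scaduto \cite{Sc}: the image of $\Pi$ is always dense, and $\Pi$ is onto if $b^+=1$. He has similar results in dimensions divisible by four. Kotschick and Morgan \cite{KM} bypassed (2) for the group $SO(3)$. They used gluing near the ideal reducible connections to argue that the jump of the invariants does not depend on where a wall is crossed (see also \cite{FL}). We know of no earlier answer to (2) or (3) for general $X$.

Our aim is to answer all three questions with one statement:
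\begin{quote}
\emph{For every closed connected oriented manifold of dimension $2n\ge4$ and every open set $U$ in the period domain, $\Pi:\Pi^{-1}(U)\to U$ is a weak homotopy equivalence.}
\end{quote}
The argument is divided into three parts, followed by an appendix.

\smallskip
{\sc Part 1.} Sections 1--3 replace metrics by closed forms. The distance from $\Pi(g)$ to a given period point is controlled by an $L^2$ energy. Minimizing the energy density over all inner products, separately at each point, gives a metric-free quantity that we call the \emph{mass} of a form. Proposition~\ref{realize} converts families of forms back into families of metrics, and Proposition~\ref{thom} bounds the mass of Thom forms by intersection numbers.

Concentrating classes on submanifolds and degenerating the metric is also the mechanism behind Scaduto's density theorem. Maps that crush open sets onto sets of lower dimension are familiar from work on systolic freedom \cite{KS}, and the pointwise minimization is of the type studied by Kempf and Ness \cite{KN}.

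\smallskip
{\sc Part 2.} Section 4 constructs a contraction of the space of closed representatives that keeps the mass under control. This gives the main result, Theorem~\ref{main}, and the surjectivity of $\Pi$. Section 5 treats all degrees at once: in dimension at least $3$, every system of inner products on cohomology that is compatible with Poincar\'e duality comes from a metric (Theorem~\ref{all}).

\smallskip
{\sc Part 3.} Section 6 returns to \eqref{0.1}. It identifies the weak homotopy type of $\Met^\circ$ and shows that the invariants of any RFC over it descend to $\D^\circ$. For $b^+=1$, this gives the chamber structure of Kronheimer's $SU(N)$ invariants for every $N$.

\smallskip
The appendix constructs the cycles used in Section 3.

\medskip
Throughout, $X$ is a closed connected oriented smooth manifold of dimension $d\ge3$. Forms and metrics are smooth and carry the $C^\infty$ topology unless stated otherwise. We write $Q(x,y)=\int_Xx\wedge y$.

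\section{Periods and energy}

Let $H$ denote either the middle cohomology $H^n(X;\R)$, when $d=2n$, or the full cohomology $H^*(X;\R)$. Set $b=\dim H$. We may assume that $b>0$. Inner products on $H$ are always required to make different degrees orthogonal.

\subsection{The period domain.}
An inner product $\gamma$ on $H$ determines an automorphism $J$ by $Q(x,y)=\gamma(Jx,y)$.

\begin{defn}
The \emph{period domain} $\D$ is the set of inner products $\gamma$ for which $J$ is orthogonal. The \emph{period map} $\Pi:\Met\to\D$ sends a metric to the $L^2$ inner product on its harmonic forms.
\end{defn}

For $\gamma=\Pi(g)$, the map $J$ is the Hodge star up to signs, so it is indeed orthogonal. If $H=H^n$ with $n$ even, then $J$ is an involution, and its $+1$ eigenspace identifies $\D$ with the Grassmannian in \eqref{0.1}. If $n$ is odd, then $J$ is a complex structure and $\D$ is a Siegel upper half-space.

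Fix $\gamma\in\D$. Every inner product has the form $\gamma'=\gamma(e^L\cdot,\cdot)$ for a unique degree-preserving symmetric $L$. The automorphism associated to $\gamma'$ is $e^{-L}J$, so
\begin{equation}\label{LJ}
\gamma'\in\D\quad\Longleftrightarrow\quad J^{-1}LJ=-L .
\end{equation}
Thus $\D$ is diffeomorphic to a euclidean space. It is totally geodesic in the symmetric space of inner products, and $\dist(\gamma,\gamma')$ is the Hilbert--Schmidt norm $|L|$. By \eqref{LJ} the spectrum of $L$ is symmetric about $0$. Hence $\tr_\gamma\gamma'=\tr e^L$ equals $\tr\cosh L$, and
\begin{equation}\label{trace}
b+\tfrac12\dist(\gamma,\gamma')^2\ \le\ \tr_\gamma\gamma'\ \le\ b\cosh\dist(\gamma,\gamma').
\end{equation}
For $c>b$, the open set
\[
U(\gamma,c)=\{\gamma'\in\D\mid \tr_\gamma\gamma'<c\}
\]
is star-shaped in the coordinate $L$, and so is contractible.

\subsection{Adapted bases.}
A basis $a_1,\dots,a_b$ of homogeneous classes is \emph{adapted} to $\gamma$ if it is $\gamma$-orthonormal and $Q(a_i,a_j)$ is a signed permutation matrix. In that case
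\begin{equation}\label{perm}
\sum_{i,j}|Q(a_i,a_j)|=b .
\end{equation}
We call $\gamma$ \emph{rational} if it takes rational values on rational classes.

\begin{lemma}\label{basis}
\begin{enumerate}
\item[(a)] Adapted bases exist, and can be chosen to depend continuously on $\gamma\in\D$.
\item[(b)] Let $H=H^n$. Each rational $\gamma$ has an adapted basis consisting of real multiples of rational classes. The sets $U(\gamma,c)$ with $\gamma$ rational form a basis for the topology of $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $Q$ is graded symmetric and $J$ is orthogonal, $J^2=\pm1$ in each degree. In a degree $k<d/2$ take any orthonormal basis, and use its image under $J$ in degree $d-k$. In the middle degree take eigenvectors of $J$ if $n$ is even, and pairs $a,Ja$ if $n$ is odd. By \eqref{LJ}, the map $e^{-L/2}$ preserves $Q$. It therefore carries this basis to one adapted to $\gamma(e^L\cdot,\cdot)$.

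(b) If $\gamma$ is rational then so is $J$, and the choices in (a) can be made over $\mathbb Q$, apart from normalizing lengths. Rational points are dense in $\D$. For $n$ even this holds because rational subspaces are dense in the Grassmannian. For $n$ odd, a rational symplectic basis determines a rational point, and $Sp(b,\mathbb Q)$ is dense in $Sp(b,\R)$, which acts transitively.

Given $\gamma_0$ and $r>0$, set $c=b+r^2/8$. By \eqref{trace}, any rational $\gamma$ close enough to $\gamma_0$ has $\gamma_0\in U(\gamma,c)$, and this set lies in the ball of radius $r$ about $\gamma_0$.
\end{proof}

\subsection{Energy.}
Let $\mathbf e_1,\dots,\mathbf e_b$ be the standard basis of euclidean $\R^b$. We regard a $b$-tuple of forms as an $\R^b$-valued form $\alpha=\sum\alpha_i\otimes\mathbf e_i$. Its energy density and energy are
\[
e(\alpha,g)=|\alpha|_g^2\,d\mathrm{vol}_g,\qquad E(\alpha,g)=\int_Xe(\alpha,g).
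\]
Harmonic forms minimize the $L^2$ norm in their classes. So if the $\alpha_i$ are closed and represent a $\gamma$-orthonormal basis, then
\begin{equation}\label{energy}
\tr_\gamma\Pi(g)\ \le\ E(\alpha,g),
\end{equation}
with equality when $\alpha$ is $g$-harmonic. The same minimizing property shows that $\Pi$ is continuous, even for the $C^0$ topology on metrics.

\section{The mass of a form}

By \eqref{trace} and \eqref{energy}, we can force $\Pi(g)$ to lie near $\gamma$ by making $E(\alpha,g)$ close to $b$. No derivatives of $g$ occur in the energy, so $g$ can be chosen one point at a time.

\subsection{Definition and first properties.}

\begin{defn}
The \emph{mass density} $m(\alpha)$ of an $\R^b$-valued form is the infimum, at each point $x$, of $e(\alpha,g)$ over all inner products $g$ on $T_xX$. The \emph{mass} is $M(\alpha)=\int_Xm(\alpha)$.
\end{defn}

The density $m(\alpha)$ is bounded and upper semicontinuous, hence integrable. It satisfies $m(\lambda\alpha)=\lambda^2m(\alpha)$ for $\lambda\in\R$.

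\begin{lemma}\label{crush}
\begin{enumerate}
\item[(a)] If $\iota_v\alpha=0$ for some nonzero $v\in T_xX$, then $m(\alpha)=0$ at $x$. In particular, $m(\alpha)$ vanishes wherever $\alpha$ is pulled back from a manifold of dimension less than $d$.
\item[(b)] If $f:X\to X$ is a smooth map of degree one with $\det df\ge0$, then $M(f^*\alpha)=M(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a coframe $e^1,\dots,e^d$ with $e^j(v)=0$ for $j>1$. Then $\alpha$ does not involve $e^1$. For $g=t^2(e^1)^2+\sum_{j>1}(e^j)^2$, the energy density is proportional to $t$. Let $t\to0$.

(b) We have $m(f^*\alpha)=f^*m(\alpha)$. This is clear where $df$ is invertible, and elsewhere both sides vanish by (a). Almost every point of $X$ is a regular value. Each regular value has exactly one preimage, because all preimages count positively toward the degree. Now change variables.
\end{proof}

\begin{lemma}\label{decomp}
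Suppose that at some point
\[
\alpha=1\otimes w_0+\sum_{s=1}^r\theta_s\otimes w_s,\qquad w_s\in\R^b,
\]
where each $\theta_s$ is a decomposable form of degree $0<k_s<d$, and $\theta_1\wedge\dots\wedge\theta_r\ne0$. Then $m(\alpha)=0$ at that point unless $r=2$ and $k_1+k_2=d$, in which case
\[
m(\alpha)\le2\,|w_1|\,|w_2|\,|\theta_1\wedge\theta_2| .
\]
Similarly, if $\alpha=1\otimes w_0+\theta\otimes w$ with $\theta$ of degree $d$, then $m(\alpha)\le2|w_0||w||\theta|$.
\end{lemma}

\begin{proof}
If $\sum k_s<d$, then Lemma~\ref{crush}(a) applies. Otherwise $r\ge2$, and the tangent space splits into blocks on which the $\theta_s$ are volume forms. Take an inner product that makes the blocks orthogonal and has volume form $v_s\theta_s$ on the $s$th block. Then
\[
e(\alpha,g)=v_1\cdots v_r\Big(|w_0|^2+\sum_s|w_s|^2v_s^{-2}\Big)\,|\theta_1\wedge\dots\wedge\theta_r| .
\]
If $r\ge3$, let all $v_s$ be equal and tend to $0$. If $r=2$, let $v_1v_2\to0$ and optimize the ratio $v_1/v_2$. For the last statement, an inner product with volume form $v|\theta|$ has energy density $(v|w_0|^2+v^{-1}|w|^2)|\theta|$. Optimize $v$.
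\end{proof}

\subsection{From forms to metrics.}
The infimum that defines $m$ is usually not attained. A small convex correction remedies this, uniformly in families.

\begin{prop}\label{realize}
Let $\alpha_z$ and $h_z$ be continuous families of $\R^b$-valued forms and of metrics, parameterized by a compact space $K$. Suppose that $M(\alpha_z)<c$ for all $z\in K$. Then there is a continuous family of metrics $G_z$ such that:
\begin{enumerate}
\item[(a)] $E(\alpha_z,G_z)<c$ for all $z$.
\item[(b)] $G_z$ depends on $z$ only through the pair $(\alpha_z,h_z)$.
\item[(c)] There is a homotopy from $h_z$ to $G_z$, continuous in $z$, through metrics $g$ with $E(\alpha_z,g)\le E(\alpha_z,h_z)$.
\end{enumerate}
\end{prop}

\begin{proof}
The inner products on $T_xX$ form the complete, simply connected, nonpositively curved space $GL(d,\R)/O(d)$. In a suitable coframe, any geodesic has the form $g_t=\sum_je^{2t\lambda_j}(e^j)^2$. Writing $\alpha=\sum_Ie^I\otimes\alpha_I$, we have
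\[
e(\alpha,g_t)=\sum_I|\alpha_I|^2\exp\Big(t\sum_{j\notin I}\lambda_j-t\sum_{j\in I}\lambda_j\Big)\,|e^1\wedge\dots\wedge e^d| .
\]
So $e(\alpha,\cdot)$ is convex. The function $\dist(\cdot,h)^2$ is smooth and proper, and has positive definite Hessian. For $\ep>0$, it follows that
\begin{equation}\label{Phi}
g\ \mapsto\ e(\alpha,g)+\ep\,\dist(g,h)^2\,d\mathrm{vol}_h
\end{equation}
has a unique minimum at each point $x$, and that this minimum is nondegenerate. By the implicit function theorem, the minimizer is a smooth function of the values of $\alpha$ and $h$ at $x$. It therefore defines a metric $G^\ep_z$ that depends continuously on $z$.

Let $F_\ep(z)$ be the integral over $X$ of the minimum value of \eqref{Phi}. This is a continuous function of $z$. As $\ep\downarrow0$, the integrand decreases pointwise to $m(\alpha_z)$, so $F_\ep(z)$ decreases to $M(\alpha_z)$. The open sets $\{F_\ep<c\}$ thus increase and cover $K$, and one of them is all of $K$. Fix that $\ep$ and set $G_z=G^\ep_z$. Then (a) and (b) hold.

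Comparing with the value of \eqref{Phi} at $g=h_z$ gives $e(\alpha_z,G_z)\le e(\alpha_z,h_z)$ at every point. By convexity, the pointwise geodesic from $h_z$ to $G_z$ satisfies (c).
\end{proof}

\section{Forms concentrated on cycles}

By a \emph{framed cycle} of codimension $k$, with $0<k<d$, we mean an immersion $\iota:\Sigma\to X$ of a closed connected $(d-k)$-manifold, together with a trivialization of its normal bundle. The trivialization orients $\Sigma$. It also extends $\iota$ to a local diffeomorphism
\[
\iota:\Sigma\times D_\eta\to X,
\]
where $D_\eta\subset\R^k$ is the open ball of small radius $\eta$. Points of $\Sigma\times D_\eta$ are written $(y,v)$. Choose a function $\rho\ge0$ with compact support in $D_{\eta/4}$ and integral $1$. The \emph{Thom form} $\tau$ is the pushforward of $\rho(v)\,dv^1\wedge\dots\wedge dv^k$, obtained by summing over preimages. It is closed and Poincar\'e dual to $\iota_*[\Sigma]$, with a suitable orientation convention.

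\begin{defn}\label{tight}
Framed cycles $\Sigma_1,\dots,\Sigma_r$ of codimensions $k_1,\dots,k_r$ form a \emph{tight family} if:
\begin{enumerate}
\item[(i)] At each point of $X$, the conormal spaces of all the sheets through that point are linearly independent.
\item[(ii)] Whenever $k_i+k_j=d$, including the case $i=j$, the number of ordered pairs of distinct points $y\in\Sigma_i$, $y'\in\Sigma_j$ with the same image equals $|Q([\tau_i],[\tau_j])|$.
\end{enumerate}
\end{defn}

Lemma~\ref{cycles} in the appendix shows that any finite list of nonzero rational classes, of degrees strictly between $0$ and $d$, is represented up to positive multiples by a tight family.

\begin{prop}\label{thom}
If the family is tight and $\eta$ is small enough, then for all $w_0,\dots,w_r\in\R^b$
\[
M\Big(1\otimes w_0+\sum_i\tau_i\otimes w_i\Big)\ \le\ \sum_{i,j\ge1}|w_i|\,|w_j|\,\big|Q([\tau_i],[\tau_j])\big| .
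\]
\end{prop}

\begin{proof}
At a point $x$, the form $\sum\tau_i\otimes w_i$ has one decomposable term for each preimage of $x$ in $\bigsqcup\Sigma_i\times D_\eta$. As $\eta\to0$, distinct preimages of a point stay a definite distance apart, because $\iota$ is a local diffeomorphism along a compact set. By compactness and (i), when $\eta$ is small the nonzero terms have nonzero wedge product.

Lemma~\ref{decomp} then shows that the mass density vanishes except where two sheets of complementary codimension overlap. For small $\eta$, each such overlap lies near one of the crossings counted in (ii). The normal coordinates $v,v'$ of the two sheets form a chart there. So a crossing of $\Sigma_i$ with $\Sigma_j$ contributes at most
\[
2|w_i||w_j|\int\rho(v)\rho(v')\,dv\,dv'=2|w_i||w_j| .
\]
Each crossing gives two ordered pairs, so the bound follows from (ii).
\end{proof}

\section{The period map in the middle degree}

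In this section $d=2n\ge4$ and $H=H^n(X;\R)$. Fix a rational point $\gamma\in\D$ and an adapted basis $a_1,\dots,a_b$ as in Lemma~\ref{basis}(b). Let $\mathcal Z$ be the affine space of closed $n$-forms $\sum\alpha_i\otimes\mathbf e_i$ with $[\alpha_i]=a_i$.

\subsection{A contraction that controls the mass.}
A straight line in $\mathcal Z$ can pass through forms of very large mass. We avoid this by first putting a form into a standard position along a tight family, which can be done at no cost.

\begin{prop}\label{contract}
There are a form $A\in\mathcal Z$ with $M(A)\le b$, and a homotopy $R_s:\mathcal Z\to\mathcal Z$ from the identity to the constant map $A$, such that
\[
M(R_s\alpha)\le\max\{M(\alpha),b\}\qquad\text{for all $s$ and $\alpha$.}
\]
\end{prop}

\begin{proof}
By Lemma~\ref{cycles} there is a tight family $\Sigma_1,\dots,\Sigma_b$ with $a_i=t_i[\tau_i]$ and $t_i>0$. Its union $\Sigma$ is immersed with finitely many transverse double points. Choose disjoint closed coordinate balls $B_p$ centered at the double points. Around the preimages of the double points, choose unions $\Delta\subset\operatorname{int}\Delta'$ of small concentric closed discs in $\Sigma$, with $\iota(\Delta')$ in the interior of $\bigcup B_p$. Take $\eta$ so small that Proposition~\ref{thom} applies, that
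\[
\iota(\Delta'\times D_\eta)\subset\bigcup B_p,
\]
and that each point of the open set
\[
T=\iota\big((\Sigma\setminus\Delta)\times D_\eta\big)
\]
has only one preimage in $\Sigma\times D_\eta$. We use $(y,v)$ as coordinates on $T$, and write $\pi(y,v)=y$. Set
\[
A=\sum_it_i\,\tau_i\otimes\mathbf e_i .
\]
Then $A\in\mathcal Z$, and $M(A)\le b$ by Proposition~\ref{thom} and \eqref{perm}.

The homotopy has four stages, each parameterized by $s\in[0,1]$. At each stage, $\alpha$ denotes the output of the previous one.

\smallskip
\emph{Stage 1: crushing the balls.} On slightly larger disjoint balls, define
\[
f_s(x)=\big(1-s\chi(|x|)\big)x,
\]
where $\chi$ is nonincreasing, equals $1$ on $B_p$, and vanishes near the boundary. Extend $f_s$ by the identity. The radial profile of $f_s$ is nondecreasing, so $\det df_s\ge0$. Since $f_s$ is homotopic to the identity, the forms $f_s^*\alpha$ lie in $\mathcal Z$. They have mass $M(\alpha)$ by Lemma~\ref{crush}(b). At $s=1$ they vanish on $\bigcup B_p$.

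\smallskip
\emph{Stage 2: crushing the normal discs.} Let $\psi:\Sigma\to[0,1]$ vanish near $\Delta$ and equal $1$ near $\Sigma\setminus\operatorname{int}\Delta'$. Let $\chi$ now be nonincreasing, equal to $1$ on $[0,\eta/2]$, and zero near $\eta$. On $T$, set
\[
f_s(y,v)=\big(y,\,(1-s\psi(y)\chi(|v|))\,v\big),
\]
and extend by the identity. The differential is block triangular with nonnegative determinant, so the forms $f_s^*\alpha$ again lie in $\mathcal Z$ and have mass $M(\alpha)$.

The maps $f_s$ preserve $\iota(\Delta'\times D_\eta)$, so these forms still vanish there. Over the rest of $\Sigma$, the map $f_1$ retracts the discs $D_{\eta/2}$ to their centers. At the end of this stage we therefore have
\begin{equation}\label{pulled}
\iota^*\alpha=\pi^*\nu\qquad\text{on }\Sigma\times D_{\eta/2},
\end{equation}
where $\nu$ is an $\R^b$-valued $n$-form on $\Sigma$ that vanishes on $\Delta'$.

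\smallskip
\emph{Stage 3: normalizing $\nu$.} Let $p_i=\int_{\Sigma_i}\nu\in\R^b$. Its $j$th component is $\pm Q(a_j,a_i)/t_i$. Because the basis is adapted,
\begin{equation}\label{pi}
t_i\,|p_i|=1 .
\end{equation}
Fix a nonnegative $n$-form $\sigma_i$ on $\Sigma_i$ with integral $1$ and support disjoint from $\Delta'$. Put $\nu'=\sum\sigma_i\otimes p_i$.

Each $\Sigma_i$ is connected, so $\nu'-\nu$ is exact. We can write $\nu'-\nu=d\kappa$, where $\kappa$ vanishes near $\Delta$ and depends continuously on $\nu$. To do so, start with the primitive given by Hodge theory for a fixed metric on $\Sigma$. On the discs $\Delta'$ it is closed and has degree $n-1\ge1$, so the Poincar\'e lemma gives it a canonical primitive $\lambda$ there. Now subtract $d(\phi\lambda)$, where $\phi$ is a fixed function that equals $1$ near $\Delta$ and is supported in $\operatorname{int}\Delta'$.

Let $\beta$ equal $1$ on $[0,\eta/4]$ and have support in $[0,\eta/2)$. Consider
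\[
\alpha+s\,d\big(\beta(|v|)\,\pi^*\kappa\big)\ \in\ \mathcal Z .
\]
This differs from $\alpha$ only on $T\cap\{|v|<\eta/2\}$. By \eqref{pulled}, on that set it is pulled back by the map
\[
(y,v)\mapsto\big(y,\beta(|v|)\big)\in\Sigma\times\R .
\]
The target has dimension $n+1<2n$. By Lemma~\ref{crush}(a), the mass density vanishes on this set for every $s$, so the mass does not change.

Let $V=\iota(\Sigma\times D_{\eta/4})$. At the end of this stage, $\alpha=\pi^*\nu'$ on $V\cap T$, and $\alpha=0$ on $V\setminus T$.

\smallskip
\emph{Stage 4: interpolation.} Put $\alpha_s=(1-s)\alpha+sA$. Outside $V$ we have $A=0$, so $m(\alpha_s)=(1-s)^2m(\alpha)$. On $V\setminus T$ we have $m(\alpha_s)=s^2m(A)$. On the part of $V\cap T$ that lies over $\Sigma_i$,
\[
\alpha_s=(1-s)\,\pi^*\sigma_i\otimes p_i\ +\ s\,t_i\,\rho(v)\,dv^1\wedge\dots\wedge dv^n\otimes\mathbf e_i .
\]
By Lemma~\ref{decomp} and \eqref{pi}, this part has mass at most $2s(1-s)$. Adding the contributions gives
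\[
M(\alpha_s)\ \le\ (1-s)^2M(\alpha)+s^2b+2s(1-s)b\ =\ b+(1-s)^2\big(M(\alpha)-b\big).
\]
This is at most $\max\{M(\alpha),b\}$.

\smallskip
Every stage is continuous in $s$ and in the initial form. Their concatenation is the required homotopy.
\end{proof}

\subsection{The main theorem.}
We will use McCord's criterion \cite[Theorem 6]{Mc}: a continuous map $f:Y\to B$ is a weak homotopy equivalence if $f^{-1}(U)\to U$ is one for every $U$ in some basis for the topology of $B$.

\begin{theorem}\label{main}
Let $X$ be a closed connected oriented manifold of dimension $2n\ge4$, and let $\Pi:\Met\to\D$ be the period map on $H^n(X;\R)$. For every open set $U\subseteq\D$, the map
\[
\Pi:\Pi^{-1}(U)\to U
\]
is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
By McCord's criterion and Lemma~\ref{basis}(b), we may assume that $U=U(\gamma,c)$ with $\gamma$ rational and $c>b$. This set is contractible, so we must show that $\Pi^{-1}(U)$ is weakly contractible. It is nonempty, by Proposition~\ref{realize} applied to the single form $A$, together with \eqref{energy}.

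Let $z\mapsto g_z$ be a map from a sphere $S^j$ to $\Pi^{-1}(U)$. Let $\omega_z\in\mathcal Z$ be the $g_z$-harmonic representative. It depends continuously on $z$, and
\[
M(\omega_z)\le E(\omega_z,g_z)=\tr_\gamma\Pi(g_z)<c .
\]
Fix a metric $g_*$. Apply Proposition~\ref{realize}, with $K=S^j\times[0,1]$, to
\[
\alpha_{z,s}=R_s\omega_z,\qquad h_{z,s}=(1-s)g_z+sg_* .
\]
Its hypothesis holds by Proposition~\ref{contract}. The resulting metrics $G_{z,s}$ lie in $\Pi^{-1}(U)$, by part (a) and \eqref{energy}. By part (b), $G_{z,1}$ is independent of $z$. By part (c) and \eqref{energy}, the family $g_z=h_{z,0}$ is homotopic to $G_{z,0}$ within $\Pi^{-1}(U)$. Hence the original map is null-homotopic.
\end{proof}

\begin{cor}\label{onto}
The period map is onto. In particular, every maximal positive subspace of the second cohomology of a closed oriented $4$-manifold is the space of self-dual harmonic forms of some smooth metric.
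\end{cor}

\begin{proof}
We have $\D\cong\R^m$, and may assume that $m\ge1$. If $\Pi$ missed a point $\gamma$, then Theorem~\ref{main} would give a weak equivalence from the convex set $\Met$ to $\D\setminus\{\gamma\}\simeq S^{m-1}$. This is impossible.
\end{proof}

\begin{rem}
For $n$ odd, Corollary~\ref{onto} says that every principally polarized abelian variety of dimension $b/2$ is the middle Jacobian of some metric on $X$. This fails for surfaces of genus at least $4$. Our proof uses $n\ge2$ in Stage 3 and in Lemma~\ref{cycles}. Theorem~\ref{main} concerns preimages of open sets. We do not claim that the fibers over single points are contractible.
\end{rem}

\section{Periods in all degrees}

We now take $H=H^*(X;\R)$, in any dimension $d\ge3$. A point of $\D$ consists of an arbitrary inner product on $H^k$ for each $k<d/2$ and, if $d$ is even, a point of the middle period domain. The inner product on $H^0$ records the volume.

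\begin{theorem}\label{all}
For every closed connected oriented manifold of dimension $d\ge3$, the period map on $H^*(X;\R)$ is onto.
\end{theorem}

\begin{proof}
Fix $\gamma_0\in\D$, and let $B\subset\D$ be the closed unit ball about it. Choose adapted bases $a_i(\gamma)$ that depend continuously on $\gamma\in B$, with $a_1\in H^0$ and $a_b\in H^d$.

Fix a small $\delta>0$. By compactness, there are a finite partition of unity $\{\phi_\mu\}$ on $B$ and nonzero rational classes $a_{\mu i}$, for $1<i<b$, such that $a_{\mu i}$ has the same degree as $a_i$ and
\begin{equation}\label{approx}
|a_{\mu i}-a_i(\gamma)|_\gamma<\delta\qquad\text{whenever }\phi_\mu(\gamma)\ne0 .
\end{equation}
Apply Lemma~\ref{cycles} to the entire list $\{a_{\mu i}\}$. This gives Thom forms $\tau_{\mu i}$ of a single tight family, with $a_{\mu i}=t_{\mu i}[\tau_{\mu i}]$ and $t_{\mu i}>0$. Take their supports small enough for Proposition~\ref{thom}, and so that they miss some ball in $X$. For $1<i<b$, set
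\[
\alpha_i(\gamma)=\sum_\mu\phi_\mu(\gamma)\,t_{\mu i}\,\tau_{\mu i} .
\]
Let $\alpha_1(\gamma)$ be the constant function $a_1(\gamma)$. Let $\alpha_b(\gamma)$ be the multiple of a fixed nonnegative $d$-form, supported in that ball, that represents $a_b(\gamma)$.

By the last statement of Lemma~\ref{decomp}, the ball contributes at most $2|Q(a_1,a_b)|=2$ to the mass of $\alpha(\gamma)$. Proposition~\ref{thom} bounds the rest. Since $J$ is orthogonal, \eqref{approx} gives
\[
|Q(a_{\mu i},a_{\nu j})|\le|Q(a_i,a_j)|+3\delta\qquad\text{whenever }\phi_\mu(\gamma)\phi_\nu(\gamma)\ne0 .
\]
Using \eqref{perm}, we obtain
\[
M(\alpha(\gamma))\ \le\ 2+\sum_{\mu,\nu}\phi_\mu\phi_\nu\sum_{1<i,j<b}|Q(a_{\mu i},a_{\nu j})|\ <\ b+4b^2\delta .
\]
Proposition~\ref{realize} now provides a continuous family of metrics $G_\gamma$ with $E(\alpha(\gamma),G_\gamma)<b+4b^2\delta$.

By \eqref{approx}, we have $[\alpha_i(\gamma)]=Sa_i(\gamma)$ for a linear map $S$ whose $\gamma$-operator norm satisfies $\|S-1\|\le\delta\sqrt b$. Therefore
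\[
\tr_\gamma\Pi(G_\gamma)\ \le\ \|S^{-1}\|^2\,E(\alpha(\gamma),G_\gamma)\ \le\ \frac{b+4b^2\delta}{(1-\delta\sqrt b)^2} .
\]
If $\delta$ is small, \eqref{trace} shows that the map $F(\gamma)=\Pi(G_\gamma)$ moves every point of $B$ a distance less than $1$. The geodesic homotopy from the inclusion to $F$ then avoids $\gamma_0$ on $\partial B$. Thus $F|_{\partial B}$ has degree one about $\gamma_0$, and so $\gamma_0\in F(B)$.
\end{proof}

\section{Walls and relative fundamental classes}

In this section $X$ has dimension $4$, $H=H^2(X;\R)$, and $b^+\ge1$. We regard $\D$ as the Grassmannian of maximal positive subspaces. Theorem~\ref{main} also holds for the Banach manifolds of $C^l$ metrics on which Fredholm theory is usually done. Indeed, $\Pi^{-1}(U)$ is open, and compact families in it can be smoothed within it.

\subsection{The complement of the walls.}
A real class $\xi$ with $\xi^2<0$ determines a \emph{wall}
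\[
\D_\xi=\{H^+\in\D\mid H^+\perp\xi\} .
\]
This is the period domain of $\xi^\perp$, a totally geodesic submanifold of codimension $b^+$. We have $\Pi(g)\in\D_\xi$ exactly when the $g$-harmonic representative of $\xi$ is anti-self-dual.

Fix $C>0$ and a set $\W$ of integral classes with $-C\le\xi^2<0$. If $\gamma\in\D_\xi$, then $\gamma(\xi,\xi)=-\xi^2\le C$. So the walls for $\xi\in\W$ are locally finite. Let $\D^\circ$ be their complement, and set $\Met^\circ=\Pi^{-1}(\D^\circ)$, as in \eqref{0.1}. When $b^+=1$, the components of $\D^\circ$ are called \emph{chambers}.

\begin{theorem}\label{walls}
The map $\Pi:\Met^\circ\to\D^\circ$ is onto and is a weak homotopy equivalence. Consequently:
\begin{enumerate}
\item[(a)] If $b^+=1$, then the metrics with periods in any one chamber form a nonempty, weakly contractible set.
\item[(b)] If $b^+\ge2$, then $H_j(\Met^\circ;\Z)=0$ unless $j$ is a multiple of $b^+-1$.
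\end{enumerate}
\end{theorem}

\begin{proof}
The first statement follows from Theorem~\ref{main} and Corollary~\ref{onto}. Part (a) follows because chambers are convex subsets of hyperbolic space.

For (b), write $k=b^+$. After exhausting $\D$ by balls, it suffices to prove the vanishing for the complement $Y$ of finitely many distinct walls in a convex open set. We do this for all real quadratic spaces with $b^+=k$, by the usual induction on the number of walls.

Single out one wall $\D_\xi$. Let $Y'$ be the complement of the others, and let $Y''=Y'\cap\D_\xi$. Another wall $\D_\zeta$ either misses $\D_\xi$, or meets it in the wall defined by the projection of $\zeta$ to $\xi^\perp$. So the inductive hypothesis applies to both $Y'$ and $Y''$. The Thom isomorphism gives an exact sequence
\[
H_{j-(k-1)}(Y'')\to H_j(Y)\to H_j(Y') .
\]
The outer terms vanish unless $k-1$ divides $j$.
\end{proof}

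Theorem~\ref{main} also determines the homology of the walls in the space of metrics.

\begin{cor}\label{acyclic}
For each real class $\xi$ with $\xi^2<0$, the set $\Pi^{-1}(\D_\xi)$ is nonempty and path-connected, and has the homology of a point.
\end{cor}

\begin{proof}
This set is the zero locus of the section $g\mapsto\xi^+$ of the bundle of self-dual harmonic forms over $\Met$. That section is transverse to zero, by the following argument of Donaldson (cf. \cite[\S4.3]{DK}). Variations of the conformal structure are sections $\mu$ of $\mathrm{Hom}(\Lambda^-,\Lambda^+)$. If $\theta$ is the anti-self-dual harmonic representative of $\xi$, then the derivative of $\xi^+$ is, up to sign, the harmonic projection of $\mu(\theta)$. A self-dual harmonic form $\omega$ orthogonal to all of these has $\theta\otimes\omega\equiv0$, and so vanishes by unique continuation.

Thus $W=\Pi^{-1}(\D_\xi)$ is a closed cooriented submanifold of codimension $k=b^+$ in the convex set $\Met$. By Theorem~\ref{main}, its complement is weakly equivalent to $\D\setminus\D_\xi\simeq S^{k-1}$. The Thom isomorphism gives
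\[
H_j(W)\cong H_{j+k}(\Met,\Met\setminus W)\cong\widetilde H_{j+k-1}(S^{k-1}).\qedhere
\]
\end{proof}

For example, reversing the orientation shows that any two cohomologous symplectic forms on a $4$-manifold are joined by a path of closed forms in the same class, each of which is self-dual for some metric.

\subsection{Invariants.}
Let $\oM\to\P$ be a Fredholm thin compactification in the sense of \cite[Definition 2.1]{IP2}. By \cite[Theorem 2.3]{IP2} it has an RFC. This assigns a \v Cech homology class $[\oM_p]^{rfc}$ to each fiber, in such a way that the classes at the two ends of any path $\sigma$ in $\P$ have the same image in $\check H_*(\oM_\sigma)$. A continuous map $f:\oM\to Z$ and a class $\beta\in\check H^*(Z)$ then give numbers
\[
I_\beta(p)=\big\langle f_*[\oM_p]^{rfc},\,\beta\big\rangle
\]
that are constant on the path components of $\P$ \cite[Corollary 1.4]{IP2}.

In gauge theory, a parameter $p$ consists of a metric $r(p)\in\Met^\circ$ and, possibly, a small perturbation.

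\begin{theorem}\label{descent}
Suppose that $r:\P\to\Met^\circ$ is continuous and induces a bijection on path components. If $\Pi(r(p))$ and $\Pi(r(q))$ lie in the same component of $\D^\circ$, then there is a path $\sigma$ in $\P$ from $p$ to $q$, and
\[
[\oM_p]^{rfc}=[\oM_q]^{rfc}\qquad\text{in }\check H_*(\oM_\sigma).
\]
Each $I_\beta$ is the pullback of a unique locally constant function on $\D^\circ$.
\end{theorem}

\begin{proof}
By Theorem~\ref{walls}, $\Pi\circ r$ induces a bijection on path components. The rest follows from the properties of the RFC recalled above.
\end{proof}

The same reasoning applies to any invariant that is unchanged along paths in $\Met^\circ$, however it is constructed. Here is the principal example.

Let $E$ be a $U(N)$ bundle such that $c_1(E)$ takes a value coprime to $N$ on some integral homology class, and let $\kappa$ be its instanton number. Kronheimer \cite{Kr} defines an invariant of $E$ using any metric for which neither the moduli space of $E$ nor its lower Uhlenbeck strata contain a reducible connection. He shows that the invariant is unchanged along paths of such metrics. His hypothesis $b^+\ge2$ serves to provide these paths.

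\begin{cor}\label{SUN}
Let $b^+=1$, and let $\W$ be the set of all integral classes with $-N^3\kappa/2\le\xi^2<0$. Then Kronheimer's invariant of $E$ is defined for every chamber, and depends on the metric only through the chamber of its period point.
\end{cor}

\begin{proof}
Suppose that a projectively anti-self-dual connection, on a bundle with the same $c_1$ and instanton number $\kappa'\le\kappa$, preserves a splitting $E_1\oplus E_2$ with ranks $N_1$ and $N_2$. The class
\[
\xi=Nc_1(E_1)-N_1c_1(E)
\]
is then anti-self-dual. It is nonzero in real cohomology, by coprimality. The instanton numbers $\kappa_1,\kappa_2$ of the summands are nonnegative, and
\[
\kappa'=\kappa_1+\kappa_2-\frac{\xi^2}{2NN_1N_2} .
\]
Hence $0<-\xi^2\le2NN_1N_2\,\kappa\le N^3\kappa/2$, so $\xi\in\W$. Thus no metric in $\Met^\circ$ admits such a connection. Now apply Theorem~\ref{walls}(a).
\end{proof}

No condition on $\pi_1(X)$ enters this argument, and no information about neighborhoods of the reducible connections is needed. The corollary does not compute the difference between the invariants of two chambers.

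\subsection{Families of manifolds.}
Invariants of a bundle of $4$-manifolds require a fiberwise metric that avoids the walls. The existence and classification of such metrics now reduce to a finite-dimensional problem.

\begin{cor}
Consider a bundle over a finite CW complex with fiber $X$, whose structure group consists of orientation-preserving diffeomorphisms that preserve $\W$. The period map is a weak homotopy equivalence from the space of fiberwise metrics that lie in $\Met^\circ$ to the space of sections of the associated flat bundle with fiber $\D^\circ$.
\end{cor}

\begin{proof}
The map $\Pi$ is equivariant, so it defines a map between the associated bundles with fibers $\Met^\circ$ and $\D^\circ$. By Theorem~\ref{walls}, this map is a weak equivalence on each fiber. Induction over the cells of the base shows that it is a weak equivalence on spaces of sections.
\end{proof}

\appendix
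\section{Tight families of cycles}

The construction below combines standard immersion theory with the familiar device of removing pairs of intersection points by adding tubes.

\subsection{Tubes.}
Let $0<k<d$. Suppose that a chart $\R^k\times\R^{d-k}$, with coordinates $(u,v)$, contains two framed sheets
\[
\{(\pm1,0,\dots,0)\}\times\R^{d-k}
\]
with opposite coorientations. After a homotopy of the framings over a large disc, these sheets are the framed zero set of $\big(\pm(u_1^2-1),u_2,\dots,u_k\big)$. Replace them by the framed zero set of
\begin{equation}\label{tube}
\Big(\pm\big(u_1^2-1+2\chi(|v|)\big),\,u_2,\dots,u_k\Big).
\end{equation}
Here $\chi$ is nonincreasing, has small support, equals $1$ near $0$, and has $\chi'\ne0$ where $\chi=\frac12$.

This operation removes a disc from each sheet and joins the sheets by a tube $S^{d-k-1}\times[0,1]$. The new immersion is framed and represents the same homology class. The tube misses $\R^k\times\{0\}$, and lies as close as we like to the segment between the two sheets.

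\subsection{Existence.}

\begin{lemma}\label{cycles}
Let $d\ge3$, and let $u_1,\dots,u_r$ be nonzero rational cohomology classes of degrees $0<k_i<d$. Then there is a tight family of framed cycles such that each $[\tau_i]$ is a positive multiple of $u_i$.
\end{lemma}

\begin{proof}
\emph{Framed immersions.} Let $u$ be one of the classes, of degree $k$. By Serre's theorem \cite{Se}, stable cohomotopy and cohomology agree rationally. So for large $l$, a positive multiple of $u$ is represented by a map $X\times\R^l\to S^{k+l}$ that is constant outside a compact set. The preimage of a regular value is a closed framed submanifold $\Sigma$. Its projection $f:\Sigma\to X$ is dual to that multiple of $u$, and
\[
T\Sigma\oplus\R^{k+l}\cong f^*TX\oplus\R^l .
\]
Since $d>\dim\Sigma$, we can cancel $\R^l$ and obtain an oriented isomorphism $T\Sigma\oplus\R^k\cong f^*TX$. By Hirsch's theorem \cite{Hi}, $f$ is then homotopic to an immersion with trivialized normal bundle. Put it in general position. If $2k=d$, replace it by two parallel copies, so that the number of double points is even.

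\smallskip
\emph{Connectedness.} Join the components of $\Sigma$ by tubes \eqref{tube} along generic arcs in $X$. For $k\ge2$, the chart along an arc can be chosen to make the coorientations opposite. For $k=1$, use an arc that leaves both components on their positive sides. Tubes may cross other sheets, since we only need an immersion. When $2k=d$, generic arcs miss the other sheets, so the number of double points stays even.

Do this for each $u_i$, and perturb the resulting cycles $\Sigma_i$ so that Definition~\ref{tight}(i) holds.

\smallskip
\emph{Cancelling intersections.} Suppose that $k_i+k_j=d$, and that $k=k_i\le k_j$. Then $\Sigma_j$ has dimension $k$, and $\Sigma_i$ has dimension $d-k\ge2$. Suppose that sheets of $\Sigma_i$ cross $\Sigma_j$ at two points with opposite signs. We allow $i=j$.

Join these points by an embedded arc in $\Sigma_j$ whose interior meets no other sheet of dimension $k$. This is possible: if $2k<d$ then sheets of dimension $k$ are disjoint, while if $2k=d$ they meet in finitely many points and $k\ge2$. Choose a chart along the arc in which this sheet of $\Sigma_j$ is $\R^k\times\{0\}$, and add the tube \eqref{tube} to $\Sigma_i$.

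This removes the two crossings and keeps $\Sigma_i$ connected. A thin tube meets no sheet of dimension $k$, so no new crossings between sheets of complementary dimensions appear. A $C^1$-small perturbation restores (i) without changing the number of such crossings.

After finitely many steps, all crossings of a given complementary pair $\Sigma_i,\Sigma_j$ have the same sign. There is one special case, $i=j$ with $k$ odd. There the sign of a double point changes when its two sheets are interchanged, so any two double points can be cancelled. Their number is even, so all of them are removed, in agreement with $Q(u_i,u_i)=0$.

Finally, the normal bundles are trivial, so $Q([\tau_i],[\tau_j])$ is, up to an overall sign, the signed count of the ordered pairs in Definition~\ref{tight}(ii), even when $i=j$. Since all the signs agree, (ii) holds.
\end{proof}

\end{document}
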